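# Genus one mirror symmetry for Calabi–Yau complete intersections in toric Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the genus one conjecture of Bershadsky–Cecotti–Ooguri–Vafa for the Batyrev–Borisov mirror pair of every ample partition of the toric boundary of a smooth projective toric variety. Thus the analytic torsion of the mirror computes the genus one Gromov–Witten invariants, in every dimension $n\ge3$ and every Picard rank. We also obtain a closed formula for these invariants.

## 1. Introduction

### 1.1 Previous results

Bershadsky, Cecotti, Ooguri and Vafa [BCOV] predicted that the genus one Gromov–Witten potential of a Calabi–Yau manifold is a combination of analytic torsions of its mirror. This combination, the BCOV invariant, was constructed in [FLY, EFM1]. Zhang extended it to pairs [Z1, Z2]. Fu and Zhang [FZ] proved its birational invariance and defined it for varieties with canonical singularities.

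To our knowledge, the prediction itself, formulated precisely in [EFM2], was known in dimension at least three only in the following cases.

- The quintic threefold: Fang–Lu–Yoshikawa [FLY] and Zinger [Zi].
- Hypersurfaces in projective space: Eriksson–Freixas i Montplet–Mourougane [EFM2] and [Zi].
- The intersection of two cubics in $\mathbb P^5$: Eriksson–Pochekai [EP] and Popa [P].
- Products of known cases: Abánades-Joglar–Eriksson [AE].

Apart from products, these have Picard rank one. On the Gromov–Witten side, closed formulas were known for complete intersections in projective space [Zi, P, KL], and for some two-parameter models with one parameter set to zero [L].

### 1.2 Setting

Let $V$ be a smooth projective toric variety of dimension $d$, with fan $\Sigma$, primitive ray generators $v_1,\dots,v_m$ and toric divisors $D_i$. Let $\{1,\dots,m\}=J_1\sqcup\dots\sqcup J_r$ be a partition such that **each $L_a=\sum_{i\in J_a}D_i$ is ample**. Let $X$ be a general complete intersection of type $(L_1,\dots,L_r)$, of dimension $n=d-r\ge3$. Write
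$$\mathsf H^k=H^{2k}(V,\mathbb C),\qquad \mathsf H=\bigoplus_k \mathsf H^k,\qquad \mathsf L=L_1\cdots L_r .$$

Fix a basis $p_1,\dots,p_\rho$ of $\operatorname{Pic}V$ consisting of ample classes. For $q\in(\mathbb C^*)^\rho$ put $\log q=\sum p_j\log q_j$ and $q^\beta=\prod q_j^{p_j\cdot\beta}$. With $N_\beta=\deg[\overline M_{1,0}(X,\beta)]^{\rm vir}$, the genus one potential is
$$F_1(Q)=-\frac1{24}\int_Xc_{n-1}(X)\log Q+\sum_{\beta\neq0}N_\beta Q^\beta .$$
The mirror map is $\log Q=\log q+I_1/I_0$, where
$$I(q,z)=\sum_{\beta\text{ effective}} q^\beta\prod_a\prod_{j=1}^{L_a\cdot\beta}(L_a+jz)\prod_i\frac{\prod_{j\le0}(D_i+jz)}{\prod_{j\le D_i\cdot\beta}(D_i+jz)}=I_0+\frac{I_1}z+\cdots .$$

Number the rays so that $v_1,\dots,v_d$ span a cone. Define monomials $c_i(q)$ by $c_1=\dots=c_d=1$ and $\sum D_i\log c_i=\log q$. Put
$$f_a=1-\sum_{i\in J_a}c_ix^{v_i},\qquad \Omega=\operatorname{Res}\frac{d\log x_1\wedge\dots\wedge d\log x_d}{f_1\cdots f_r}.$$
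The Batyrev–Borisov mirror $\overline Y_q$ [B, BB] is the closure of $\{f_1=\dots=f_r=0\}\subset(\mathbb C^*)^d$ in the toric variety of the Newton polytope of $\prod f_a$. Let $Y_q$ be the closure in a fixed projective toric resolution. It is smooth for $q$ in the complement $\mathcal U$ of a hypersurface $\Delta$. We normalize the reduced polynomial equation $\Delta(q)$ by $\Delta(0)=1$.

Let $\tau(\overline Y_q)$ be the logarithmic BCOV invariant of [FZ]. When $\overline Y_q$ has a projective crepant resolution, as it does for $n=3$, this is the logarithm of the usual BCOV invariant of that resolution, up to an additive constant.

Let $\mathcal H\subset H^n(Y_q)$ be the smallest flat subbundle containing $\Omega$. Proposition 6.1 shows that the rest of the cohomology has locally constant Hodge structure, and that the limit of $\mathcal H$ at $q=0$ is Hodge–Tate. Hence near $q=0$,
$$\mathcal H^{p,n-p}\cong F^p\cap W_{2p}\cong\operatorname{Gr}^W_{2p}.$$
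Let $\eta_p$ be the frame of $\det\mathcal H^{p,n-p}$ corresponding to a flat frame of $\det \operatorname{Gr}^W_{2p}$. These are the canonical frames of [EFM2]. We write $\|\cdot\|$ for Hodge norms.

### 1.3 New results

**Theorem A (the BCOV conjecture).** The series $F_1$ converges for small $Q$, and near $q=0$
$$(-1)^n\tau(\overline Y_q)=4\operatorname{Re}F_1(Q(q))+\frac{\chi(X)}{12}\log\|\eta_n\|^2-\sum_{p=0}^np\log\|\eta_p\|^2+\text{constant}.$$

For the closed formula, let $\mathsf A=\mathsf H/\operatorname{Ann}(\mathsf L)$, and regard $e^{\log q}I(q,1)$ as a vector in $\mathsf A/\mathsf A^{>k}$. Consider all determinants whose columns are derivatives of this vector of order at most $k$ in the $\log q_j$. We show that there is a unique series $\mathsf W_k=1+O(q)$ such that the quotients of these determinants by $\mathsf W_k$ are polynomials with no common factor.

**Theorem B.**
$$F_1(Q(q))=\frac{\chi(X)}{24}\log I_0-\frac1{24}\int_Xc_{n-1}(X)\log q-\frac12\sum_{k=0}^{n-1}\log\mathsf W_k-\frac{(n+1)(3n-2)}{48}\log\Delta .$$

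**Corollary C.** For $n=3$, the multi-parameter formula predicted in [BCOV, HKTY] holds:
$$F_1=\frac12\log\Big[I_0^{\chi(X)/12-3-\rho}\,\det\Big(\frac{\partial\log q}{\partial\log Q}\Big)\,\Delta^{-1/6}\prod_jq_j^{-c_2(X)\cdot p_j/12}\Big].$$

These results cover all Calabi–Yau complete intersections of dimension at least three in projective space. They also cover the anticanonical hypersurfaces of all smooth toric Fano varieties of dimension at least four, including the 124 toric Fano fourfolds. For $V=\mathbb P^d$, Theorem B is the formula of [Zi, P, KL]. As in [EFM2], the additive constant is not determined. We do not treat singular $V$, or $L_a$ that are only nef.

**Method.** We compare two connections on the BCOV line bundle. One is algebraic and comes from stationary phase; its main term is the isomonodromic form in Givental's genus one formula [G]. The other comes from the Quillen metric. We show that their singularities agree. Matching singularities is also the strategy of [FLY, EFM2]. The new ingredients are the algebraic connection, its residue along $\Delta$, and a degeneration formula for Zhang's invariant of pairs.

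## 2. Degeneration of the BCOV invariant of a pair

Let $Y$ be a projective manifold with a Kähler metric $g$. Put $\Xi=\sum(-1)^pp\,\Omega_Y^p$. The line
$$\det R\Gamma(\Xi)\otimes\overline{\det R\Gamma(\Xi)}=\bigotimes_k(\det H^k(Y,\mathbb C))^{(-1)^kk}$$
has an integral generator. Let $\tau_0(Y,g)$ be the logarithm of its Quillen norm.

Let $\gamma$ be a holomorphic top form with simple normal crossing (snc) divisor $\sum m_jZ_j$; we allow $m_j=0$. Put
$$Z_J=\bigcap_{j\in J}Z_j,\qquad \mathsf w_J=\prod_{j\in J}\frac{-m_j}{m_j+1},\qquad \chi_{\rm st}(A)=\sum_J\mathsf w_J\,\chi(A\cap Z_J).$$
Thus $\chi_{\rm st}$ is the Euler characteristic in which a point $x$ has weight $\prod_{Z_j\ni x}(m_j+1)^{-1}$. Zhang's invariant [Z2] is
$$\tau(Y,\gamma)=\sum_J\mathsf w_J\Big(\tau_0(Z_J,g)-\frac1{12}\int_{Z_J}c_{\rm top}(TZ_J,g)\log|\gamma_J|^2-\sum_{j\in J}\frac{m_j+1}{12}\int_{Z_J}\widetilde c_{J,j}\Big).\tag{2.1}$$
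Here $\gamma_J$ is the leading coefficient of $\gamma$ along $Z_J$, and $\widetilde c_{J,j}$ is the Bott–Chern form of $TZ_J\subset TZ_{J\setminus j}$.

We use three facts from [Z2, FZ].

1. The number $\tau(Y,\gamma)$ is independent of $g$. Changing the resolution changes it by a topological constant.
2. In a smooth family,
$$\frac{\bar\partial\partial}{2\pi i}\tau(Y,\gamma)=\sum_J\frac{\mathsf w_J}2\sum_{p,p'}(-1)^{p+p'}(p-p')\,c_1\big(H^{p,p'}(Z_J)\big).\tag{2.2}$$
3. For our family,
$$\tau(\overline Y_q)=\tau(Y_q,\Omega)+\tfrac1{12}\chi_{\rm st}(Y_q)\log\|\Omega\|^2+\text{constant}.\tag{2.3}$$

Write $\varphi\sim\kappa\log|t|^2$ if the difference is $o(\log|t|)$ as $t\to0$. The next result extends the formula of [EFM1] for Kulikov degenerations to pairs.

**Proposition 2.1.** Let $\mathcal Y\to\mathbb D$ be the restriction to a small disc of a morphism from a projective manifold to a curve, with reduced fibre $Y_0=\sum E_i$. Let $\gamma$ be a meromorphic section of $K_{\mathcal Y/\mathbb D}$ with divisor $\sum\nu_iE_i+\sum m_j\mathcal Z_j$. Assume that the $\mathcal Z_j$ are horizontal, that $m_j\ge0$, and that $\sum E_i+\sum\mathcal Z_j$ is snc. Then $\tau(Y_t,\gamma_t)\sim\kappa\log|t|^2$, where
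$$12\kappa=\sum_{i<i'}\chi_{\rm st}(E_{ii'}^\circ)-\sum_i\nu_i\,\chi_{\rm st}(E_i^\circ).$$
Here $E_i^\circ$ and $E_{ii'}^\circ$ consist of the points lying on exactly the indicated components of $Y_0$.

*Proof.* We use an elementary estimate (compare [Y, Lemma 4.4]). Let $\mathcal W\to\mathbb D$ be proper with smooth total space, let $\phi$ be a smooth form, and let $s$ be a meromorphic section of a Hermitian line bundle such that $W_0\cup\operatorname{div}s$ is snc. Then
$$\int_{W_t}\phi\log|s|^2\sim\Big(\int_{(\operatorname{div}s)_{\rm vertical}}\phi\Big)\log|t|^2.\tag{2.4}$$
Indeed, locally $t=\prod x_i^{k_i}$, and $\log|x_i|/\log|t|$ is bounded. It tends to $1/k_i$ or $0$ near smooth points of $(W_0)_{\rm red}$. Small neighbourhoods of the other points have uniformly small volume in $W_t$. Horizontal components contribute $O(1)$.

*Step 1: choice of metric.* Let $h$ be any Hermitian metric on $TY$. Define $\tau_0(Y,h)$ using the Quillen metric for $g$ on $TY$ and $h$ on $\Xi$, corrected by the Bott–Chern term $\int\widetilde{\rm Td}(g,h)\operatorname{ch}(\Xi,h)$. By the anomaly formula [BGS], this is independent of $g$ and satisfies the same curvature formula as in the Kähler case. Zhang's proof of fact 1 uses only that formula, so (2.1) may be computed with $h$.

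We take for $h$ a smooth metric on the relative logarithmic tangent bundle $T_{\log}$, which is a vector bundle on $\mathcal Y$. We take for $g$ the restriction of a Kähler metric on the total space.

*Step 2: we claim that*
$$\tau_0(Y_t,h)\sim\frac1{12}\sum_{i<i'}\chi(E^\circ_{ii'})\log|t|^2.\tag{2.5}$$
Extend $\Xi$ by relative logarithmic forms. After blowing up away from $Y_0$, these extend to vector bundles on the compact total space. Let $\sigma$ be a frame of the determinant of cohomology of $\Xi$ at $t=0$.

By [St, Sc], $\log\|\sigma\|_{L^2}=O(\log|\log|t||)$, while the integral generator has constant $L^2$ norm. We may therefore replace the integral generator by $\sigma\otimes\bar\sigma$.

Let $\widetilde{\mathcal Y}$ resolve the Gauss map. Then $TY_t$ extends to a subbundle $U$ of the pullback of $T\mathcal Y$, with quotient $U'$. The Jacobian ideal defines a divisor $\widetilde E$ lying over $\operatorname{Sing}Y_0$. Yoshikawa's theorem [Y, Theorem 1.1] says that
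$$\log\|\sigma\|^2_{\rm Quillen}\sim\Big(\int_{\widetilde E}{\rm Td}(U)\frac{{\rm Td}(U')-1}{c_1(U')}\operatorname{ch}\Xi\Big)\log|t|^2 .$$

For the correction term, let $\iota:T_{\log}\to U$ be the natural map. Resolve the closure of the family of graphs of $\zeta\iota$, $\zeta\in\mathbb P^1$, in the Grassmann bundle of $T_{\log}\oplus U$. The Bott–Chern class is the integral over $\mathbb P^1$ of $\pm\log|\zeta|^2$ times the Todd form of the tautological bundle. So (2.4) applies. The vertical components of $\operatorname{div}\zeta$ lie over $\operatorname{Sing}Y_0$.

The total coefficient of $\log|t|^2$ is thus the pairing of $\operatorname{ch}\Xi$ with a homology class on $\operatorname{Sing}Y_0$. If $n=\dim Y_t$, this space has dimension $n-1$, and
$$\operatorname{ch}\Xi=-c_{n-1}(T_{\log})+\text{terms of higher degree}.$$
Only the multiplicities of the class along the components of the $E_i\cap E_{i'}$ matter. They are computed at general points, where both constructions are those for $x_0x_1=t$ times a polydisc. So they equal one universal constant.

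Since $\int_{E_i\cap E_{i'}}c_{n-1}(T_{\log})=\chi(E_{ii'}^\circ)$, this proves (2.5) up to a universal factor. For elliptic curves degenerating to a fibre with two nodes, Kronecker's limit formula gives $\tau_0\sim\frac2{12}\log|t|^2$. This fixes the factor.

*Step 3.* Apply (2.5) to every $\mathcal Z_J$. The forms $\widetilde c_{J,j}$ come from exact sequences of logarithmic tangent bundles on $\mathcal Z_J$, so their integrals are bounded. By (2.4), the remaining integral in (2.1) has coefficient $\sum_i\nu_i\chi(E_i^\circ\cap\mathcal Z_J)$. Sum with the weights $\mathsf w_J$. ∎

**Corollary 2.2.** Suppose that a family of $n$-folds with smooth total space acquires one node, away from the zeros of $\gamma$, and is otherwise a smooth family of pairs. Then $\tau(Y_t,\gamma_t)\sim\kappa_n\log|t|^2$, where
$$\kappa_n=\frac{n+1}{24}\quad(n\text{ odd}),\qquad \kappa_n=\frac{2-n}{24}\quad(n\text{ even}).$$

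*Proof.* Take a square root of $t$ and blow up the node. The new component is a quadric $Q_n$ with $\nu=n-1$, attached along a quadric $Q_{n-1}$. Hence $24\kappa_n=\chi(Q_{n-1})-(n-1)\chi(S^n)$. ∎

These are the values found in [EFM1] for Calabi–Yau fibres.

## 3. The mirror family

### 3.1 The Cayley cone

Put $\ell=d+r$, and let $\mathbf e_a$ be the standard basis of $\mathbb Z^r$. Set
$$\hat v_i=(v_i,\mathbf e_a)\ \ (i\in J_a),\qquad \hat v_{m+a}=(0,\mathbf e_a),\qquad c_{m+a}=-1.$$
In coordinates $\xi=(x,y_1,\dots,y_r)$ on $(\mathbb C^*)^\ell$, define
$$f=\sum_{i=1}^{m+r}c_i\xi^{\hat v_i}=-\sum_ay_af_a,\qquad y=y_1\cdots y_r .$$
Let $C$ be the cone generated by the $\hat v_i$. Let $S=\mathbb C[C\cap\mathbb Z^\ell]$, graded by total degree in the $y_a$. Put $h_k=\dim\mathsf H^k$ and $\mu=\sum h_k$.

**Lemma 3.1.** The cones $\hat\sigma$ generated by the $\hat v_i$ with $v_i\in\sigma$ and all the $\hat v_{m+a}$ give a unimodular triangulation $\hat\Sigma$ of $C$. Every proper face of $C$ is a cone of $\hat\Sigma$. The interior monomials span $yS$. The ring $S$ is Gorenstein and generated in degree one, with Hilbert series $\sum h_kT^k/(1-T)^\ell$.

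*Proof.* Let $\varphi_a$ be the piecewise linear function on $\Sigma$ equal to $1$ on $v_i$ for $i\in J_a$, and to $0$ on the other generators. The support of $\hat\Sigma$ is $\{(v,s):s_a\ge\varphi_a(v)\text{ for all }a\}$.

By ampleness each $\varphi_a$ is strictly convex. So this support is $C$, and its facets are the sets $\{v\in\sigma,\ s_a=\varphi_a(v)\}$ with $\sigma$ maximal. The interior lattice points are given by $s_a\ge\varphi_a(v)+1$.

A normal semigroup ring is Cohen–Macaulay, with its interior ideal as canonical module, so $S$ is Gorenstein. Its Hilbert series is that of the Stanley–Reisner ring of $\hat\Sigma$. ∎

**Lemma 3.2.**

1. For every $q\in(\mathbb C^*)^\rho$, $Y_q$ is transverse to all boundary orbits. For $q\in\mathcal U$, it is connected and $H^{n,0}(Y_q)=\mathbb C\Omega$.
2. The common zeros of the $\xi_j\partial_jf$ in $\operatorname{Proj}S$ lie in the torus. They exist exactly when $q\in\Delta$.
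3. The set $\Delta$ is irreducible and misses a small punctured polydisc at $q=0$. If it is a hypersurface, then at its general point $\{f=0\}\subset\operatorname{Proj}S$ and $Y_q$ each have exactly one singular point, a node. Their total spaces over a transverse disc are smooth.

*Proof.* A failure of transversality, or a common zero on the boundary, gives a linear relation among the $\hat v_i$ on a proper face of $C$. Lemma 3.1 excludes this. The Jacobian criterion then gives (2).

For $\emptyset\ne A\subset\{1,\dots,r\}$, consider the Newton polytope of $\prod_{a\in A}f_a$. A relative interior lattice point gives a point of degree $|A|$ interior to the face $\{s_a=0,\ a\notin A\}$ of $C$. If $A$ is proper, this face is unimodular with more than $|A|$ generators, so there is no such point. Otherwise there is exactly one. The Koszul resolution gives $h^0(\mathcal O_{Y_q})=h^n(\mathcal O_{Y_q})=1$. The form $\Omega$ is holomorphic because $0$ is interior to the full Newton polytope.

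Every polynomial with monomials $\xi^{\hat v_i}$ and nonzero coefficients is a unique torus translate of one of our $f$. So $\Delta$ is a slice of the dual variety of $\operatorname{Proj}S$, and it is irreducible. Near $q=0$, the monomial of the principal determinant attached to $\hat\Sigma$ dominates [GKZ, Ch. 10], so $\Delta$ misses a punctured polydisc.

Biduality [GKZ, Ch. 1] gives the assertions about $\{f=0\}$. At its node, $f_1,\dots,f_{r-1}$ are part of a coordinate system. Splitting off the hyperbolic planes $y_af_a$, $a<r$, gives the assertions about $Y_q$. ∎

We will see in §6 that $\Delta$ is a hypersurface.

A *test curve* is a map $\mathbb C^*\to(\mathbb C^*)^\rho$, $q_j=q_j^0t^{a_j}$, where $q^0$ is general and $(a_j)\in\mathbb Z_{>0}^\rho$ avoids a suitable finite set of hyperplanes. It meets $\Delta$ transversally at general points. Write
$$\alpha=\sum a_jp_j=\sum\alpha_iD_i,\qquad c_i=c_i^0t^{\alpha_i}.$$

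### 3.2 The large complex structure limit

**Proposition 3.3.** We have $\chi_{\rm st}(Y_q)=(-1)^n\chi(X)$. On a test curve, as $t\to0$,
$$(-1)^n\tau(Y_q,\Omega)\sim-\frac1{12}\Big(\int_Xc_{n-1}(X)\,\alpha\Big)\log|t|^2 .$$

*Proof.* For $w\in\mathbb R^d$ put
$$\psi_a(w)=\max\Big(0,\ \max_{i\in J_a}\big(-\alpha_i-\langle w,v_i\rangle\big)\Big),\qquad\psi=\sum_a\psi_a .$$
The cells on which all $\psi_a$ are affine are the projections of the faces of
$$\Pi=\{(w,s):s_a\ge0,\ \ \langle w,v_i\rangle+\alpha_i+s_a\ge0\text{ for }i\in J_a\}$$
that lie on the graph of $(\psi_a)$.

The slice of $\Pi$ at $s$ is the moment polytope of the ample class $\alpha+\sum s_aL_a$. So the faces $\Pi_{\sigma,A}$ are indexed by a cone $\sigma\in\Sigma$ and the set $A=\{a:s_a=0\}$.

On such a cell, the initial form of $f_a$ has $k_a=|\sigma\cap J_a|+\mathbf 1_{a\in A}$ monomials. Since $\sigma$ is unimodular, the initial system defines the product of a torus with the varieties
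$$\{u_1+\dots+u_{k_a}=0\}\subset(\mathbb C^*)^{k_a}/\mathbb C^*.$$
Such a factor is empty if $k_a=1$, and has Euler characteristic $(-1)^{k_a}$ if $k_a\geq2$.

After replacing $t$ by a power, the cell decomposition has a projective unimodular subdivision [KKMS]. The closure of our family in the resulting toric variety is transverse to all orbits, so Proposition 2.1 applies. A vertex $w$ gives a vertical divisor with $\nu=\psi(w)$. A primitive recession ray $w'$ gives a horizontal divisor whose multiplicity is $\psi^\infty(w')-1$, where $\psi^\infty$ is the recession function of $\psi$.

Let $\delta$ be a cell of the subdivision, with $j+1$ vertices and rays $w_1',\dots,w_k'$. Its stratum lies on exactly $j+1$ vertical components. The stratum has a torus factor, and hence Euler characteristic zero, unless $\delta$ has full dimension in an original cell. For lattice measure,
$$\epsilon^{\dim\delta}\int_\delta e^{-\epsilon\psi}=\frac1{\prod_i\psi^\infty(w_i')}\cdot\begin{cases}1-\epsilon\nu+O(\epsilon^2),&j=0,\\ \epsilon+O(\epsilon^2),&j=1,\\ O(\epsilon^2),&j\ge2.\end{cases}$$
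Also $\chi_{\rm st}(Y_t)=\sum\chi_{\rm st}(E_i^\circ)$. Therefore, modulo $\epsilon^2$,
$$\chi_{\rm st}(Y_t)+12\kappa\epsilon=\sum_{(\sigma,A):\ \text{all }k_a\ge2}(-1)^{\sum k_a}\,\epsilon^{\dim\Pi_{\sigma,A}}\int_{\Pi_{\sigma,A}}e^{-\epsilon\sum s_a}.$$

Put $D_\sigma=\prod_{i\in\sigma}D_i$. The slice of $\Pi_{\sigma,A}$ at $s$ has volume $\int_VD_\sigma e^{\alpha+\sum s_aL_a}$. Integrating over $s$, the term of $(\sigma,A)$ without its sign is
$$\int_VD_\sigma\, e^{\epsilon\alpha}\prod_{a\notin A}(1-L_a)^{-1}.$$
We may sum over all subsets $\sigma$, since $D_\sigma=0$ for non-cones. The sum then factors over $a$. With $\pi_a=\prod_{i\in J_a}(1-D_i)$, the cases $a\in A$ and $a\notin A$ add up to
$$(1-\pi_a)+\frac{\pi_a-1+L_a}{1-L_a}=\frac{\pi_aL_a}{1-L_a}.$$
By adjunction,
$$\chi_{\rm st}(Y_t)+12\kappa\epsilon\equiv\int_Xe^{\epsilon\alpha}\,c(T^*X)\pmod{\epsilon^2}.\qquad∎$$

## 4. An algebraic connection

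On $M=S[z]\otimes\mathcal O_{\mathcal U}$, with $\deg z=1$, consider the commuting operators of degree one
$$\lambda_j=z\,\xi_j\partial_j+\xi_j\partial_jf\quad(1\le j\le\ell),\qquad \nabla=z\,d_q+d_qf .$$
By Lemmas 3.1 and 3.2, the $\xi_j\partial_jf$ form a regular sequence. So $R=M/(\lambda,z)$ is a graded vector bundle with $\operatorname{rk}R_k=h_k$.

Any homogeneous lift $e=(e_1,\dots,e_\mu)$ of a local frame of $R$ is a basis of $M$ over $\mathcal O[\lambda,z]$. By a *basis* we always mean such a lift. It determines a frame $\eta(e)$ of
$$\Lambda=\bigotimes_k(\det R_k)^{\otimes(d-k)}.$$
Write $\nabla e=e\,B$ with $B=B_0+zB_1+\cdots$, and put $\mathsf N=\operatorname{diag}(d-\deg e_i)$.

For each $q\in\mathcal U$, the map $(\xi_j\partial_jf):\operatorname{Spec}S\to\mathbb C^\ell$ is finite of degree $\mu$. So for general $\lambda$, the function
$$W=f-\sum_j\lambda_j\log\xi_j$$
has $\mu$ nondegenerate critical points $\sigma$, with critical values $u_\sigma$. Omitting the Gaussian power of $z$, the formal stationary phase expansion of $\int e^{W/z}\phi\,d\log\xi$ at $\sigma$ is
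$$\Phi_\sigma(\phi)=e^{u_\sigma/z}\big(\Psi_{0,\sigma}(\phi)+z\Psi_{1,\sigma}(\phi)+\cdots\big),\qquad \Psi_{0,\sigma}(\phi)=\frac{\phi(\sigma)}{\sqrt{\operatorname{Hess}_\sigma W}}.$$
The map $\Phi_\sigma$ is linear over $\mathbb C[\lambda,z]$, by integration by parts, and $z\,d\Phi_\sigma(\phi)=\Phi_\sigma(\nabla\phi)$.

Let $\Psi_k$ be the matrix $(\Psi_{k,\sigma}(e_i))$. The matrix $\Psi_0$ is invertible, because $e$ is a basis of the functions on the critical set. Define
$$\theta(e)=\sum_\sigma(\Psi_1\Psi_0^{-1})_{\sigma\sigma}\,du_\sigma+\operatorname{Tr}\big(\mathsf N B_1|_{\lambda=0}\big)-\frac1{12}\sum_\sigma d\log\Psi_{0,\sigma}(y).\tag{4.1}$$
All differentials are in $q$. The expression is symmetric in the critical points, so it is rational in $(q,\lambda)$ when $e$ is algebraic. At any $q\in\mathcal U$ where $e$ is a basis, it is regular for general $\lambda$.

**Lemma 4.1.** The forms $\theta(e)$ define a connection on $\Lambda$. That is, if $P$ is a change of basis with diagonal blocks $P_{[k]}$ in degree $k$, then
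$$\theta(eP)=\theta(e)+\sum_k(d-k)\,d\log\det P_{[k]}.$$

*Proof.* Write $P=P_0+zP_1+\cdots$ and $T=P_1P_0^{-1}$. Since $\operatorname{diag}(du_\sigma)\Psi_0=\Psi_0B_0$, the first term of (4.1) changes by $\operatorname{Tr}(B_0T)$. This is a homogeneous polynomial of degree zero in $\lambda$, so we may evaluate it at $\lambda=0$.

There $[\mathsf N,P_0]=0$ and $[\mathsf N,B_0]=-B_0$. The new matrix $B_1$ is
$$P_0^{-1}\big(B_1+[B_0,T]\big)P_0+P_0^{-1}dP_0.$$
So the second term changes by $-\operatorname{Tr}(B_0T)+\operatorname{Tr}(\mathsf NP_0^{-1}dP_0)$. The third term does not involve $e$. ∎

We will use Stirling's formula in the following form. Up to its leading factor, the expansion of $\int e^{(w-s\log w)/z}w^b\,d\log w$ is
$$1-\frac{b^2-b+\frac16}{2s}\,z+O(z^2).\tag{4.2}$$

## 5. The connection computes the Gromov–Witten invariants

### 5.1 The flat basis

Let $\mathsf H_T$ be the Stanley–Reisner ring of $\hat\Sigma$, with generators $D_1,\dots,D_{m+r}$. Put $L_a=-D_{m+a}$ and $\lambda=\sum D_i\hat v_i$. This is the equivariant cohomology of $V$ for the torus of $\bigoplus L_a^{-1}$. It is free over $\mathbb C[\lambda]$ and reduces to $\mathsf H$ at $\lambda=0$.

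We use the standard hypergeometric series (compare [BH])
$$\mathcal I(\xi^v)=\sum_{\substack{k\in\mathbb Z^{m+r}\\ \sum k_i\hat v_i=-v}}\ \prod_ic_i^{k_i}\frac{\prod_{j\le0}(D_i+jz)}{\prod_{j\le k_i}(D_i+jz)}.$$
Termwise calculation shows that $\mathcal I$ is homogeneous and $\mathbb C[\lambda,z]$-linear, and that
$$\mathcal I(\nabla\phi)=\Big(z\,d+\sum_i D_i\,d\log c_i\Big)\mathcal I(\phi).$$

For a cone $K$ of $\hat\Sigma$, put $\phi_K=\prod_{i\in K}c_i\xi^{\hat v_i}$. The terms of $\mathcal I(\phi_K)$ have $k_i=D_i\cdot\beta-\mathbf 1_{i\in K}$ for a curve class $\beta$. A term vanishes unless $\{i:k_i<0\}$ spans a cone, which forces $\beta$ to be effective. If $\beta\neq0$, then all $k_{m+a}<0$. Thus
$$\mathcal I(\phi_K)=D_K+\mathsf L\cdot O(q),\qquad \mathcal I(y)=\mathsf L\,I(q,z),\tag{5.1}$$
where $I$ is now read equivariantly.

Choose cones $K$ such that the $D_K$ form a basis of $\mathsf H$, and let $e=(\phi_K)$. By (5.1) these elements are independent over $\mathbb C(q)[\lambda,z]$. By a dimension count in each degree, they form a basis generically.

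Expand in $1/z$ and factor, order by order in $q$,
$$\mathcal I(e)=\mathbf S\,P,\qquad \mathbf S=1+O(1/z),$$
where $P=1+O(q)$ is homogeneous and polynomial in $(\lambda,z)$. The *flat basis* is $e^\flat=eP^{-1}$. Its connection matrix is polynomial in $z$ and bounded at $z=\infty$. So $B_1=0$ in this basis.

At $\lambda=0$, $z=1$, the series $\mathcal I$ converge near $q=0$: the sum $\sum k_i$ is fixed, so the coefficients grow at most exponentially. The factorization is then a block triangular decomposition of a convergent matrix. Hence the $P_{[k]}$ converge, and $\eta(e^\flat)$ is a holomorphic frame of $\Lambda$ near $q=0$.

### 5.2 Two theorems on quasimaps

Let $F^{\rm qm}(q)$ be the generating series of the unpointed genus one quasimap invariants of $X$ in nonzero degrees. The affine cone over $X$ in $\mathbb C^m$ is a complete intersection. Indeed, a primitive collection has at least $-K_V\cdot\beta\ge r$ elements, where $\beta$ is its primitive relation, so the unstable locus has codimension at least $r$.

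The wall-crossing theorem was conjectured by Ciocan-Fontanine–Kim [CK] and proved in general by Zhou [Zh, Theorem 1.11.1]. With the divisor and dilaton equations, it gives
$$F_1(Q(q))=F^{\rm qm}(q)+\frac{\chi(X)}{24}\log I_0-\frac1{24}\int_Xc_{n-1}(X)\log q.\tag{5.2}$$

Next we state the localization formula of Kim and Lho [KL, Proposition 2.4 and Theorem 2.6]. For a class $\gamma$, let $\mathbb S(\gamma)$ be the unique series $\gamma+O(1/z)$ obtained from $I$ by applying the operators $D_i+zc_i\partial_{c_i}$ and taking combinations over $\mathbb C(\lambda)[z][[q]]$.

At the torus fixed points $\sigma$ of $V$, with $\gamma$ running through a basis, there are expansions at $z=0$
$$I|_\sigma=e^{U_\sigma/z}(r_\sigma+O(z)),\qquad \mathbb S(\gamma)|_\sigma=e^{U_\sigma/z}(\mathbb S_0+z\mathbb S_1+\cdots)_{\sigma\gamma}.$$
Put
$$k_\sigma=-\sum_{i\in\hat\sigma}\frac1{D_i|_\sigma},\qquad l_\sigma=\sum_iD_i|_\sigma\,d\log c_i.$$
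Their formula is
$$dF^{\rm qm}=\sum_\sigma\Big(-\frac{d\log r_\sigma}{24}+\frac{k_\sigma\,dU_\sigma}{24}+\frac12(\mathbb S_1\mathbb S_0^{-1})_{\sigma\sigma}\,(dU_\sigma+l_\sigma)\Big).\tag{5.3}$$

Three comments relate this to the statement in [KL].

- They write the last coefficient as the regular part at the origin of the two-point function. The identity expressing that function as $\mathbb S(z)\otimes\mathbb S(z')/(z+z')$ applied to the diagonal [CK, §3.2] gives the form above.
- They assume $H^1(L_a)=0$ on genus zero quasimaps and on unpointed genus one quasimaps. This holds by ampleness: in genus one the domain is smooth or a cycle, and $L_a$ has positive degree on each component.
- They allow arbitrary linearizations of the $L_a$. The resulting values of $\lambda$ are Zariski dense, so (5.3) holds for general $\lambda$.

**Proposition 5.1.** The connection $\theta^A=\theta-\frac1{12}\sum_\sigma k_\sigma l_\sigma$ is independent of $\lambda$ and regular on $\mathcal U$, and
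$$\theta^A(e^\flat)=2\,dF^{\rm qm}.$$
In particular, $F^{\rm qm}$ and $F_1$ converge.

*Proof.* For a maximal cone $\sigma$, use the coordinates $w_i=c_i\xi^{\hat v_i}$, $i\in\hat\sigma$. Then
$$W=\sum_{i\in\hat\sigma}\big(w_i-D_i|_\sigma\log w_i+D_i|_\sigma\log c_i\big)+\sum_{i\notin\hat\sigma}c_i\xi^{\hat v_i},$$
and the last sum is $O(q)$. This gives one critical point for each of the $\mu$ maximal cones.

Expand the exponential of the last sum and integrate termwise. If $\langle\cdot\rangle$ denotes integration against $e^{(w-D\log w)/z}d\log w$, then $\langle w^{j+1}\rangle=(D-jz)\langle w^j\rangle$. This reproduces the terms of $\mathcal I$:
$$\Phi_\sigma(\phi)=\Gamma_\sigma\,e^{\sum D_i|_\sigma\log c_i/z}\,\mathcal I(\phi)|_\sigma .$$
Here $\Gamma_\sigma$ is independent of $q$. By (4.2), up to its leading factor it equals $1+k_\sigma z/12+O(z^2)$.

By (5.1), $\mathsf L\,\mathbb S(\gamma)$ is a combination of the $\mathcal I(e^\flat_i)$ with coefficients polynomial in $z$. It has the form $\mathsf L\gamma+O(1/z)$, so it equals $\mathbf S(\mathsf L\gamma)$. The matrices $(\mathbb S(\gamma)|_\sigma)$ and $(\mathcal I(e_i^\flat)|_\sigma)$ therefore differ by a diagonal factor on the left and an invertible factor on the right, both independent of $q$ and $z$. In the flat basis we obtain
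$$du_\sigma=dU_\sigma+l_\sigma,\qquad d\log\Psi_{0,\sigma}(y)=d\log r_\sigma,\qquad(\Psi_1\Psi_0^{-1})_{\sigma\sigma}=(\mathbb S_1\mathbb S_0^{-1})_{\sigma\sigma}+\frac{k_\sigma}{12}.$$
Since $B_1=0$, (5.3) becomes $\theta^A(e^\flat)=2\,dF^{\rm qm}$.

The right side is independent of $\lambda$. By Lemma 4.1, so is $\theta^A(e)$ for every basis $e$. At any given $q\in\mathcal U$ we may then choose $\lambda$ general, which proves regularity. ∎

## 6. Hodge theory of the mirror

The bundle $\mathcal M=M/(\lambda,z-1)$ is flat. It is filtered by the images $\mathcal M_{\le k}$ of $S_{\le k}$, with graded bundle $R$. Let $\mathcal H'\subset\mathcal M$ be the flat subbundle spanned by $yS$.

The derivatives of $y$ of order at most $k$ span the image of $yS_{\le k}$. Indeed, $\nabla$ produces the $\xi^{\hat v_i}$ with $d<i\le m$, and the relations $\lambda=0$ produce the others. Near $q=0$, the map $e^{\log q}\mathcal I$ identifies $\mathcal M$ flatly with $\mathsf H$. By (5.1), it identifies $\mathcal H'$ with $\mathsf{LH}$.

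By Lemma 3.1, $S/yS$ is the Stanley–Reisner ring of the boundary of $\hat\Sigma$. So for every $q\in(\mathbb C^*)^\rho$, the assignment $c_i\xi^{\hat v_i}\mapsto D_i$ gives
$$R/yR\cong\mathsf H/\mathsf{LH}.\tag{6.1}$$
Comparing ranks, $\operatorname{Gr}\mathcal H'=yR$ on $\mathcal U$.

The first two parts of the next proposition are a form of genus zero mirror symmetry (compare [Ir]). We prove what we need.

**Proposition 6.1.**

1. There is a flat isomorphism $\mathcal H'\cong\mathcal H$ sending $y$ to $\Omega$ and $\mathcal H'\cap\mathcal M_{\le d-p}$ to $F^p$. The limit at $q=0$ is Hodge–Tate.
2. With (6.1), this gives $\Lambda\cong\bigotimes_p(\det\mathcal H^{p,n-p})^{\otimes p}$. Up to constants, $\eta(e^\flat)=\bigotimes\eta_p^{\otimes p}$ and $\eta_n=\Omega/I_0$.
3. The Hodge structures on $\mathcal H^\perp$, on $H^k(Y_q)$ for $k\ne n$, and on the cohomology of the boundary strata are locally constant.

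*Proof.* (1) Since $h^{n,0}=1$, Deligne's semisimplicity theorem [D] shows that $\mathcal H$ is an irreducible complex subvariation of Hodge structure.

As $\mathsf L\neq0$, some maximal cone $\sigma$ contains an index $i_a\in J_a$ for each $a$. Use the coordinates $w_i=c_ix^{v_i}$, $i\in\sigma$. For small $q$, the equations $f_a=0$ can be solved for $w_{i_a}\approx1$ when the other $n$ coordinates have a fixed small modulus $\epsilon$. This defines an $n$-cycle.

Its period is a constant times the integral of $d\log w/\prod f_a$, with each $w_{i_a}$ running over $\{|w|=2\}-\{|w|=\frac12\}$. On a torus with $|w_{i_a}|=2$, the constant term involves only effective classes with $L_a\cdot\beta<0$, so it vanishes. The remaining torus gives $I_0$. Thus $I_0$ is a period of $\Omega$.

An algebraic differential operator killing $y$ kills $I_0$, by (5.1). By irreducibility it kills $\Omega$. This gives a flat surjection $\mathcal H'\to\mathcal H$.

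Near $q=0$, its kernel is a monodromy-invariant subspace of $\mathsf{LH}$, and hence an ideal of $\mathsf H$. If it is nonzero, it contains $\mathsf H^d=\alpha^n\mathsf{LH}$. The logarithm of the monodromy on a test curve then has vanishing $n$-th power on $\mathcal H$. Since $\mathcal I(y)$ is bounded and the polarization is monodromy invariant, this forces $\|\Omega\|^2=O(|\log|t||^{n-1})$.

However, the solution for the $w_{i_a}$ persists on $|t|^\delta\le|w_i|\le\epsilon$ for small $\delta>0$. There $\Omega$ is comparable to $\bigwedge d\log w_i$, so $\|\Omega\|^2\ge c|\log|t||^n$. Hence the kernel is zero.

Now use the Deligne splitting $I^{p,p'}$ of the limit mixed Hodge structure on $\mathsf{LH}$. The limit of $\Omega$ is $\mathsf L$, which spans $F^n$. Since $\alpha^n\mathsf L\ne0$, we have $\mathsf L\in I^{n,n}$. Divisor classes act with type $(-1,-1)$, so $\mathsf{LH}^k=I^{n-k,n-k}$.

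By Griffiths transversality, $\mathcal H'\cap\mathcal M_{\le d-p}\subset F^p$. The ranks agree, which proves (1). Moreover $\mathcal H$ contains $H^{0,n}$, so it is real.

(2) By homogeneity, the flat basis element attached to $\gamma\in\mathsf H^k$ has image $\gamma+(\text{higher degree})$ under $\mathcal I$. By (5.1), modulo $\mathsf L$ this image has degree at most $k$, and its degree $k$ part is given by (6.1).

So the flat basis induces a constant basis of $\mathsf H/\mathsf{LH}$. For $\gamma\in\mathsf{LH}^{n-p}$, it gives the element of $F^p\cap W_{2p}$ with leading term $\gamma$. This proves (2).

(3) Restrict to a test curve. The boundary strata form smooth families over $\mathbb C^*$. At a point of $\Delta$ with local coordinate $t$, the period of $\Omega$ over the vanishing cycle is
$$t^{(n-1)/2}\cdot(\text{unit}).\tag{6.2}$$
By Picard–Lefschetz, the vanishing cycle lies in $\mathcal H$. All the variations in (3) thus have trivial local monodromy, and they extend over $\mathbb C^*$ [Sc].

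A polarized variation on $\mathbb C^*$ is locally constant, because horizontal holomorphic maps from $\mathbb C$ to a period domain are constant [GS]. Tangent vectors of test curves span the tangent space at a dense set of points, so (3) follows. ∎

The last argument also shows that $\Delta$ is a hypersurface, since $\mathcal H$ is not locally constant.

By (2.2) and Proposition 6.1, the function
$$G(e)=(-1)^n\tau(Y_q,\Omega)+\log\|\eta(e)\|^2$$
is pluriharmonic. So $\theta^B(e)=\partial G(e)$ is a second holomorphic connection on $\Lambda$.

We will use a standard fact. If a harmonic function $G$ on a punctured disc is $O(\log|t|)$, then $\partial G$ has at most a simple pole. If $G\sim\kappa\log|t|^2$, its residue is $\kappa$.

## 7. The singularities of the two connections

### 7.1 The discriminant

**Proposition 7.1.** Near a general point of $\Delta$ there is a basis $e$ in which, on a transverse algebraic curve, both $\theta^A(e)$ and $\theta^B(e)$ have a simple pole with residue
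$$-\frac{(n+1)(3n-2)}{24}.$$

*Proof.* Put $b=(n+1)/2$. Let $\mathsf p\in\operatorname{Proj}S$ be the node. By the Morse lemma with parameters, there are a coordinate $t$ on the curve and coordinates $\zeta\in\mathbb C^{\ell-1}$ at $\mathsf p$ such that
$$W=y_1\big(t+\tfrac12\zeta\cdot\zeta\big)-s\log y_1-g(\zeta,t),\qquad s=\sum_a\lambda_{d+a},\tag{7.1}$$
with $g$ holomorphic. Fix a general $\lambda$.

*Step 1: the basis.* At $t=0$, consider the graded ring
$$A=S[\epsilon]/(\xi_j\partial_jf-\lambda_j\epsilon)_j,\qquad\deg\epsilon=1.$$
The points of $\operatorname{Proj}A$ with $\epsilon\ne0$ are the critical points of $W$. They are reduced by generic smoothness. The only other point is $\mathsf p$, which is reduced by (7.1), since $s\ne0$.

So $A$ is a reduced one-dimensional Gorenstein ring with Hilbert series $\sum h_kT^k/(1-T)$. It is the coordinate ring of $\mu$ points, and $\dim A_{d-1}=\mu-1$.

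Such a set has the Cayley–Bacharach property [DGO]: an element of $A_{d-1}$ vanishing at all but one of the points is zero. The same then holds in lower degrees. We draw two conclusions.

- Evaluation of $A_{d-1}$ at the $\mu-1$ critical points is an isomorphism.
- Multiplication $\epsilon:A_{k-1}\to A_k$ is injective for $k\le d$. So $(A/\epsilon A)_k$, which is $R_k$ at $t=0$, still has dimension $h_k$.

Choose homogeneous $e_1,\dots,e_\mu\in S$ lifting bases of these spaces, with $e_\mu$ the unique element of degree $d$. They form a basis of $M$ at all nearby points of $\mathcal U$. Also $e_\mu(\mathsf p)\ne0$, since $A_d=\epsilon A_{d-1}+\mathbb Ce_\mu$. By (6.1), we may arrange that a subset of the $e_i$, containing $y$ and $e_\mu$, lies in $yS$ and gives a basis of $yR$.

*Step 2: the residue of $\theta^A$.* The $\mu-1$ critical points above move holomorphically with $t$. For the last one, denoted $*$, substitute $y_1=w/t$ and $\zeta=t^{1/2}\zeta'$. The phase becomes
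$$s\log t+w\big(1+\tfrac12\zeta'\cdot\zeta'\big)-s\log w-g(t^{1/2}\zeta',t).$$
At $t=0$ it has the nondegenerate critical point $w=s$, $\zeta'=0$.

For $\phi\in S_k$, the expansion $\Psi_*(\phi)$ is therefore $t^{(\ell-1)/2-k}$ times a series with coefficients holomorphic in $t^{1/2}$. The exponent is $-b$ for $k=d$, and $(n-1)/2$ for $\phi=y$.

Multiply the last row of $\Psi=\sum z^k\Psi_k$ by $t^b$ to obtain $\widetilde\Psi$. This matrix is holomorphic in $t^{1/2}$. At $t=0$ its last row is $(0,\dots,0,\gamma(z))$ with $\gamma(0)\ne0$. By Step 1, $\widetilde\Psi_0$ is invertible there. Integrating out $\zeta'$ shows that $\gamma(z)/\gamma(0)$ is the series (4.2).

The form $du_*$ has residue $s$, and the other $du_\sigma$ are regular. From $z\,d\Phi=\Phi B$ we see that $B$ has a simple pole, with residue
$$(s-bz)\,\widetilde\Psi^{-1}\operatorname{diag}(0,\dots,0,1)\,\widetilde\Psi\,\big|_{t=0}.\tag{7.2}$$
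Only the last column of this matrix is nonzero, and its last entry is $s-bz$. Since $B$ is polynomial in $\lambda$, these properties hold for all $\lambda$.

The last entry of $\mathsf N$ is zero, so the second term of (4.1) has no residue. The other two terms give
$$-\frac{b^2-b+\frac16}2-\frac{n-1}{24}=-\frac{(n+1)(3n-2)}{24}.$$

*Step 3: the residue of $\theta^B$.* Set $\lambda=0$ and $z=1$. Let $\overline F^p$ be the $\mathbb C\{t\}$-span of the chosen $e_i\in yS$ of degree at most $d-p$.

By (7.2), the connection on $\overline F^0$ is logarithmic, with exponents $0,\dots,0,-b$. Also $\partial_t\overline F^p\subset\overline F^{p-1}$ for $p\ge1$. No exponent is a positive integer. So for each basis element $e_i\neq e_\mu$ of $\overline F^0$ there is a holomorphic period $\varpi_i$ with $\varpi_i(e_j)|_{t=0}=\delta_{ij}$ for $j\ne\mu$.

Call the least exponent of $t$ in a period its *order*, ignoring logarithms. On $\overline F^0$ all orders are at least $-b$. Differentiation lowers a negative order by exactly one. So on $\overline F^p$ all orders are at least $\min(0,p-b)$.

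By (6.2) and Picard–Lefschetz, some period $\varpi_*(\Omega)$ contains a term $t^{b-1}$ if $n$ is even, or $t^{b-1}\log t$ if $n$ is odd. If $p<b$, then $\varpi_*$ has order exactly $p-b$ on $\partial_t^{n-p}\Omega\in\overline F^p$.

The $\varpi_i$ and $\varpi_*$ form a basis of the periods. For $p\ge1$, it follows that the least order of a maximal minor of the period matrix of $\overline F^p$ is $\min(0,p-b)$. For $p\ge b$, it is attained using the $\varpi_i$ alone. For $p<b$, replace $\varpi_j$ by $\varpi_*$, where $\varpi_*(e_j)$ has least order.

On a sector, the Hodge norm and a flat norm agree up to powers of $|\log|t||$ [Sc]. Since $\Lambda=\bigotimes_{p=1}^n\det F^p$, Corollary 2.2 gives the residue
$$(-1)^n\kappa_n+\sum_{p=1}^n\min(0,p-b)=\begin{cases}-\dfrac{n+1}{24}-\dfrac{n^2-1}8,&n\text{ odd},\\[2mm] \dfrac{2-n}{24}-\dfrac{n^2}8,&n\text{ even}.\end{cases}$$
Both values equal $-(n+1)(3n-2)/24$. ∎

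### 7.2 Infinity

**Proposition 7.2.** At the point at infinity of a test curve, $\theta^A$ and $\theta^B$ have at most simple poles in any algebraic frame of $\Lambda$.

*Proof.* Rename the local coordinate $t$, so that $c_i=c_i^0t^{\gamma_i}$ with $t\to0$. Let $\hat\gamma$ be the largest homogeneous convex function on $C$ with $\hat\gamma(\hat v_i)\le\gamma_i$. By genericity, its domains of linearity are simplicial cones, and equality holds only on their edges. After a base change its linear pieces are integral.

The monomials $t^j\xi^v$ with $j\ge\hat\gamma(v)$ span a normal semigroup ring $\widetilde S$ containing $f$. The quotient $\widetilde S/t$ is reduced and Cohen–Macaulay. Its components are the toric varieties of the maximal simplicial cones. On each component, $f$ reduces to the sum of the edge terms. So the $\xi_j\partial_jf$ form a regular sequence in $\widetilde S/t$.

Lift a homogeneous basis of the quotient to $\widetilde S$. This gives a basis $e$ of $\widetilde S[z]$ over $\mathbb C[t]_{(t)}[\lambda,z]$. Since $\nabla_{t\partial_t}$ preserves $\widetilde S[z]$, the matrix $B$ has at most a simple pole.

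For each maximal cone, rescale $\xi$ by the powers of $t$ given by the linear piece of $\hat\gamma$. All elements of $\widetilde S$ become holomorphic at $t=0$, and so does $W$ up to a constant multiple of $\log t$.

The limiting critical points, taken over all cones, are the $\mu$ reduced points of the general fibre of $\operatorname{Spec}(\widetilde S/t)\to\mathbb C^\ell$. So $\Psi_0$, $\Psi_0^{-1}$ and $\Psi_1$ are regular at $t=0$. Each term of (4.1) therefore has at most a simple pole.

For $\theta^B$, semistable reduction [KKMS] and Proposition 2.1 give $\tau(Y_q,\Omega)=O(\log|t|)$. Regularity of the connection and the norm estimates of [Sc] give $\log\|\eta(e)\|=O(\log|t|)$. ∎

## 8. Proofs of the main results

**Proof of Theorem A.** The difference $\vartheta=\theta^A-\theta^B$ is a holomorphic one-form on $\mathcal U$. Restrict it to a test curve. By Proposition 7.1, it is holomorphic on all of $\mathbb C^*$. By Proposition 7.2, it has at most a simple pole at infinity.

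At $t=0$ use the flat basis. The form $\theta^A(e^\flat)=2\,dF^{\rm qm}$ is regular. The $\eta_p$ generate the canonical extensions of the Hodge determinants, so $\log\|\eta_p\|=O(\log|\log|t||)$. By Proposition 3.3, $\vartheta$ has a simple pole with residue $\frac1{12}\int_Xc_{n-1}(X)\alpha$.

A form on $\mathbb P^1$ with these properties is its residue times $dt/t$. Varying the test curve, we get
$$\vartheta=\frac1{12}\int_Xc_{n-1}(X)\,d\log q .$$
Integrating and using (5.2),
$$(-1)^n\tau(Y_q,\Omega)+\sum_pp\log\|\eta_p\|^2=4\operatorname{Re}F_1(Q(q))-\frac{\chi(X)}{12}\log|I_0|^2+\text{constant}.$$
Now apply (2.3), with $\chi_{\rm st}(Y_q)=(-1)^n\chi(X)$ and $\eta_n=\Omega/I_0$. ∎

**Proof of Theorem B.** Let $0\le k<n$. Consider the top wedge products of derivatives of $\Omega$ of order at most $k$. They generate $\det F^{n-k}$ on $\mathcal U$, and $\det\overline F^{n-k}$ at a general point of $\Delta$. In the canonical frame, they are the determinants described in §1.3.

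One of these determinants has nonzero constant term. The ratios of the others to it are therefore rational functions regular at $q=0$. Divide the corresponding wedge product by the least common denominator of these ratios, and normalize the constant. The result $s_k$ generates $\det F^{n-k}$ on $\mathcal U$, and $\det\overline F^{n-k}$ at a general point of $\Delta$. It equals $\mathsf W_k$ times the canonical frame. This also proves the existence and uniqueness of $\mathsf W_k$.

In the frame $\bigotimes_{k<n}s_k$ of $\Lambda$, the connection form of $\theta^A$ is
$$2\,dF^{\rm qm}+\sum_{k<n}d\log\mathsf W_k.$$
Add $\frac{(n+1)(3n-2)}{24}\,d\log\Delta$. By Propositions 7.1 and 7.2, the sum restricts on each test curve to a form that is regular on $\mathbb C$, with at most a simple pole at infinity. Such a form vanishes. Integrate and apply (5.2). ∎

**Proof of Corollary C.** By the Lefschetz and Hodge index theorems, $\dim\mathsf A^1=\rho$. Hence
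$$\mathsf W_0=I_0,\qquad \mathsf W_1=I_0^{1+\rho}\det\Big(\frac{\partial\log Q}{\partial\log q}\Big).$$
The symplectic polarization identifies $\det F^1$ with $F^3$, preserving norms and canonical frames up to constants. The ratio $s_2/\Omega$ is thus a unit on $\mathcal U$, equal to a constant times $\mathsf W_2/I_0$ near $q=0$.

It has moderate growth on test curves. It has a simple pole along $\Delta$, by Step 3 of Proposition 7.1 with $b=2$. So $\mathsf W_2=I_0/\Delta$. Substitute in Theorem B. ∎

**Example.** For the bicubic in $\mathbb P^2\times\mathbb P^2$, we have $\chi=-162$ and $c_2\cdot p_j=36$. At $q_2=0$, to first order in $q_1$,
$$I_0=1+6q_1,\qquad I_1/I_0=(15p_1+33p_2)q_1,\qquad \Delta=1-81q_1.$$
Corollary C gives $N_{(1,0)}=189/12$. This is the expected contribution of the 189 lines of that class.
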